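# Asymptotic enumeration of Fully Packed Loops with an arbitrary link pattern

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the number $A_\pi$ of Fully Packed Loop configurations with link pattern $\pi$, with no restriction on $\pi$. First, $\log(A_n/A_\pi)$ is determined up to a universal factor by an explicit sum over the tree dual to $\pi$. Second, its exact value at order $n^2$ is given by a convex variational problem for maps into this tree. This extends to all link patterns the asymptotics which MacMahon's formula gives for three sets of nested arches.

## 1. Introduction

Let $A_\pi$ be the number of Fully Packed Loop configurations (FPL) on the $n\times n$ grid with link pattern $\pi$. Their total number $A_n$ is that of Alternating Sign Matrices, and satisfies $\log A_n=n^2\log\frac{3\sqrt3}{4}+o(n^2)$ by the product formula [1]. Razumov and Stroganov [2] conjectured that the $A_\pi$ form the ground state of the $O(1)$ loop model. Zinn-Justin [3] proved this for patterns with three or four little arches, by identifying both sides with numbers of lozenge tilings. Cantini and Sportiello [4] proved it in general.

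The correspondence does not say how large $A_\pi$ is. There is a product formula for three little arches [5] and a determinant for four [6], and $A_\pi$ grows polynomially when nested arches are added to a fixed pattern [7]. The general integral formulae [8] involve cancellations. They have been applied to events concerning finitely many points [9,10], and an asymptotic formula was conjectured for one symmetric family in [6, Sect. 5.2]. To our knowledge, no estimate covering all link patterns was available. We give two.

Place the $2n$ points of $\pi$ at the half-integers of $\mathbb R/2n\mathbb Z$. The arches cut the disc into $n+1$ regions. These are the vertices of a tree $T_\pi$, whose edges have length $1$ and correspond to the arches. Let $\varphi_\pi(i)$ be the region containing the integer $i$. Linear interpolation gives the *contour* $\varphi_\pi:\mathbb R/2n\mathbb Z\to T_\pi$, which traverses each edge twice. The distance $d_\pi(i,j)=d(\varphi_\pi(i),\varphi_\pi(j))$ is the number of arches separating $i$ from $j$. With $|i-j|$ the cyclic distance, set
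$$D(\pi)=\sum_{i\ne j}\frac{d_\pi(i,j)^2}{|i-j|^2}.\tag{1.1}$$
This is a discrete form of the Douglas integral of the contour.

**Theorem 1.** *There are absolute constants $c,C>0$ such that, for every $n\ge2$ and every link pattern $\pi$ with $n$ arches,*
$$A_n\,e^{-C D(\pi)}\le A_\pi\le A_n\,e^{-cD(\pi)}.$$

The quantity $D(\pi)$ ranges from order $n$ to order $n^2$. For example, under the uniform law on link patterns, $d_\pi(i,j)$ is distributed as the height of a uniform Dyck path, whose second moment is of order $|i-j|$. The geometric mean of $A_\pi/A_n$ over all link patterns is therefore $e^{-\Theta(n\log n)}$.

At order $n^2$ we obtain the exact constant. Equip the cylinder $\mathcal C=(\mathbb R/2n\mathbb Z)\times[0,\infty)$ with the $\ell^1$ distance, and define
$$E(\pi)=\inf_F\int_{\mathcal C}\sigma(\nabla F).\tag{1.2}$$
The infimum is over 1-Lipschitz maps $F:\mathcal C\to T_\pi$ which equal $\varphi_\pi$ on the boundary and are constant at large height. The function $\sigma$, defined in Sect. 4, is the surface tension of the six-vertex model at $\Delta=-1/2$.

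**Theorem 2.** *As $n\to\infty$, uniformly over all link patterns with $n$ arches,*
$$\log A_\pi=n^2\log\tfrac{3\sqrt3}{4}-E(\pi)+o(n^2).$$
*If $\pi$ is fixed and $N\pi$ is obtained by replacing each arch with $N$ parallel ones, then $N^{-2}\log(A_{Nn}/A_{N\pi})\to E(\pi)$.*

Several ideas are borrowed. The Gaussian bound on the number of crossings is Aizenman's [11]. Sect. 4 follows the scheme of Cohn, Kenyon and Propp [12]. The closest earlier result is the variational principle of Menz and Tassy [13] for uniform graph homomorphisms into a regular tree, from which we take gluing by Lipschitz extension. Here the tree depends on $\pi$ and may have an unbounded number of macroscopic or microscopic branches, and one counts percolation configurations rather than maps.

We recall the loop model to fix notation. Tile $\mathcal C$ with unit plaquettes, and choose one diagonal in each, independently and with probability $1/2$. In each plaquette draw the two quarter circles which join midpoints of adjacent sides and avoid the chosen diagonal. They form curves, called *strands*. A lattice vertex $(x,y)$ is even or odd according to $x+y$. The chosen even diagonals form critical bond percolation on a square lattice, and the odd ones form its dual. The connected components of both are called *clusters*. Almost surely the strands pair up the $2n$ boundary points, so a configuration $\omega$ has a link pattern $\pi(\omega)$.

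In Sect. 2 we encode the event $\pi(\omega)=\pi$ by height functions with values in $T_\pi$. Theorem 1 is proved in Sect. 3 and Theorem 2 in Sect. 4. Sect. 5 makes the connection with the six-vertex model and with plane partitions, and Sect. 6 lists what remains open. Throughout, $c$ and $C$ are positive absolute constants which may change from line to line.

## 2. Height functions with values in a tree

Three known results will be used.

**Theorem of [4].** $\mathbb P(\pi(\omega)=\pi)=A_\pi/A_n$.

The law of $\pi(\omega)$ is the normalized ground state; see [9] for this formulation.

**Percolation estimates [14].** For a lattice square $Q$, let $\lambda Q$ be its concentric dilate. If the side of $Q$ is at least a constant $s_0$, then $3Q\setminus Q$ contains an even circuit around $Q$ with probability at least $c$, and likewise an odd one (RSW). We also use the Harris and BK inequalities.

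**Properties of trees.** Let $T$ be a finite metric tree or $\mathbb R$. A 1-Lipschitz map from a subset of a metric space to $T$ extends to a 1-Lipschitz map on the whole space [15]. The barycenter $b(\mu)$ of a compactly supported probability measure on $T$ satisfies $d(b(\mu),b(\nu))\le W_1(\mu,\nu)$, where $W_1$ is the Wasserstein distance [16, Theorem 6.3].

Attaching a segment of length $r_i$ at each point $a_i$ gives the following form of the extension property.

**Lemma 1.** *Let $a_i$ be points of a metric space $X$, and let $t_i\in T$ and $r_i\ge0$ satisfy $d(t_i,t_j)\le d(a_i,a_j)+r_i+r_j$. Then there is a 1-Lipschitz map $\Gamma:X\to T$ with $d(\Gamma(a_i),t_i)\le r_i$ for all $i$.*

A map from the vertices of a union of plaquettes to $T$ is *admissible* for $\omega$ if it is 1-Lipschitz along lattice edges and takes the same value at the two ends of each chosen diagonal. Constant maps are admissible. Composition with a 1-Lipschitz map preserves admissibility.

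Suppose that $T$ has unit edges, with vertices coloured alternately even and odd. In $T_\pi$ we give $\varphi_\pi(i)$ the parity of $i$. Fix an edge of $T$. The *parent* of a vertex is its neighbor in the direction of that edge, the two ends of the edge being parents of each other. The *rounding* $\hat f$ of a map $f$ is defined at a lattice vertex $z$ as follows.

- If $f(z)$ is interior to an edge, $\hat f(z)$ is the end of that edge with the parity of $z$.
- If $f(z)$ is a vertex with the parity of $z$, then $\hat f(z)=f(z)$.
- Otherwise $\hat f(z)$ is the parent of $f(z)$.

Thus $d(\hat f,f)\le1$. If $f$ is 1-Lipschitz along lattice edges, then $\hat f$ is a graph homomorphism. Indeed, the images of two neighbors are at an odd distance at most $3$. Distance $3$ would require two adjacent vertices of $T$ to be replaced by their parents, but these parents are adjacent.

Rounding preserves admissibility, since the ends of a diagonal have the same parity. Also, a tree has no 4-cycle, so *a homomorphism is constant on at least one diagonal of every plaquette*.

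**Lemma 2.** *(i) If $\pi(\omega)=\pi$, there is an admissible map $f$ into $T_\pi$, equal to $\varphi_\pi$ on the boundary, such that $d(f(z),f(z'))$ is the number of boundary strands separating $z$ from $z'$.*

*(ii) If some map into $T_\pi$ equals $\varphi_\pi$ on the boundary and is constant on every cluster which meets the boundary, then $\pi(\omega)=\pi$.*

*Proof.* For (i), send $z$ to the region cut out by the $n$ boundary strands which contains it. For (ii), note that each side of a strand is bordered by a single cluster. The two boundary edges joined by a strand are therefore sent by $\varphi_\pi$ to the same edge of $T_\pi$, and so are paired in $\pi$. ∎

For a lattice square $Q$ with $3Q$ embedded in $\mathcal C$, let $N_Q$ be the number of pieces of strands which cross the annulus $3Q\setminus Q$. It depends only on the plaquettes of $3Q$. A boundary strand which separates two vertices of $Q$ must cross this annulus. Hence the map of Lemma 2(i) satisfies
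$$\operatorname{diam}f(Q)\le N_Q.\tag{2.1}$$
The following form of Aizenman's bound is proved in Appendix A.

**Lemma 3.** *$\mathbb E\,e^{cN_Q^2}\le C$, uniformly in $Q$.*

## 3. Bounds valid for all link patterns

We prove Theorem 1. Note first that the pairs of neighbors in (1.1) give $D(\pi)\ge4n$.

*Upper bound on $A_\pi$.* For $r=2,4,8,\ldots$ with $r\le n$, cover the band $r\le y\le2r$ by $2\lceil4n/r\rceil$ lattice squares of side $r/2$. This gives $O(n)$ squares $Q$, and each $3Q$ meets a bounded number of the others. The $N_Q$ therefore split into a bounded number of independent families. Lemma 3 and Hölder's inequality give
$$\mathbb E\exp\Big(c\sum_QN_Q^2\Big)\le e^{Cn}.\tag{3.1}$$

Suppose that $\pi(\omega)=\pi$. Let $b_r(i)$ be the sum of the $N_Q$ over the squares of band $r$ within horizontal distance $2r$ of $i$. Suppose $R\le|i-j|<2R$ with $R$ a power of two. Join $i$ to $j$ by going up to height $R$, across, and down. By (2.1),
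$$d_\pi(i,j)\le4+\sum_{r\le R}\big(b_r(i)+b_r(j)\big).$$
By Cauchy–Schwarz, $\big(\sum_{r\le R}b_r\big)^2\le C\sum_{r\le R}(R/r)^{1/2}b_r^2$. For given $i$ and $R$ there are $O(R)$ values of $j$, so
$$D(\pi)\le Cn+C\sum_i\sum_R\frac1R\sum_{r\le R}\Big(\frac Rr\Big)^{1/2}b_r(i)^2\le Cn+C\sum_{i,r}\frac{b_r(i)^2}{r}\le Cn+C\sum_QN_Q^2.$$
The last step holds because $b_r(i)$ has $O(1)$ terms and each square of band $r$ occurs for $O(r)$ values of $i$. With (3.1), Markov's inequality yields
$$A_\pi/A_n\le e^{Cn-cD(\pi)}.\tag{3.2}$$

It remains to remove the term $Cn$. The two plaquettes at a boundary vertex $i$ create a little arch around $i$ with probability $1/4$. Since $n\ge2$, the pattern $\pi$ has no little arch around at least $n$ vertices. At least $n/2$ of these have the same parity, and so involve disjoint pairs of plaquettes. Hence $A_\pi/A_n\le(3/4)^{n/2}$. A weighted geometric mean of this bound and (3.2), with a small enough fixed weight on (3.2), gives $A_\pi/A_n\le e^{-cD(\pi)}$.

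*Lower bound on $A_\pi$.* We first extend the contour to the cylinder. Let $\xi$ have density $(1-|t|)_+$, and put $\bar y=\min(y,2n)$. Define $F(x,y)$ as the barycenter of the law of $\varphi_\pi(x+\bar y\xi)$. Then $F(x,0)=\varphi_\pi(x)$. Using the same $\xi$ at two points shows that $F$ is 1-Lipschitz. It is constant for $y\ge2n$, because $x+2n\xi$ is uniform modulo $2n$.

For $r=1,2,4,\ldots$ with $r\le2n$, cover the band $r\le y\le2r$ by $\lceil2n/r\rceil$ squares $B$ of side $r$. Let $J_B\subset\mathbb R$ be the interval of length $7r$ centered below $B$, and set
$$k_B=1+\Big(|J_B|^{-2}\iint_{J_B\times J_B}d(\varphi_\pi(t),\varphi_\pi(t'))^2\,dt\,dt'\Big)^{1/2}.$$
A pair $(i,j)$ contributes only to bands with $r\ge c|i-j|$, and to $O(1)$ squares in each. Therefore
$$\sum_Bk_B^2\le C\big(n+D(\pi)\big)\le CD(\pi).\tag{3.3}$$

For $z=(x,y)\in2B$, the density $\kappa_z$ of $x+\bar y\xi$ is supported in $J_B$. For $z,z'\in2B$ we have $|\kappa_z-\kappa_{z'}|\le C|z-z'|/r^2$. By Kantorovich duality, for every $t'$,
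$$d(F(z),F(z'))\le\int|\kappa_z-\kappa_{z'}|(t)\;d(\varphi_\pi(t),\varphi_\pi(t'))\,dt.$$
Averaging over $t'\in J_B$ shows that
$$F\text{ is }(Ck_B/r)\text{-Lipschitz on }2B.\tag{3.4}$$

Let $h=\hat F$. This is a homomorphism equal to $\varphi_\pi$ on the boundary. Call a plaquette *even-forced* if $h$ is not constant on its odd diagonal, and *odd-forced* if $h$ is not constant on its even diagonal. No plaquette is both, and none above height $2n$ is forced.

In an even-forced plaquette, the even corners are sent to one even vertex $u$, and the odd corners to two distinct neighbors of $u$. Since $d(F,h)\le1$, the values of $F$ at the odd corners lie in two different closed branches at $u$. So $F$ takes the value $u$ on the plaquette. Likewise, $F$ takes an odd vertex as a value on every odd-forced plaquette. Consequently,
$$\text{a set }U\text{ with }\operatorname{diam}F(U)<1\text{ cannot contain forced plaquettes of both kinds.}\tag{3.5}$$

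Fix a small constant $\epsilon_0$. We impose the following requirements on $\omega$.

1. In the bottom row, and in every $B$ with $\epsilon_0r/k_B<2s_0$, each even-forced plaquette carries its even diagonal and each odd-forced plaquette carries its odd diagonal. Such a $B$ has $O(k_B^2)$ plaquettes.
2. Every other $B$ is cut into $O(k_B^2)$ squares $Q$, whose side is the largest power of two not exceeding $\epsilon_0r/k_B$. If $Q$ contains an even-forced plaquette, then $3Q\setminus Q$ contains an even circuit around $Q$. The same is required with "odd" in place of "even".

By (3.4) we can choose $\epsilon_0$ so that $7Q\subset2B$ and $\operatorname{diam}F(7Q)<1$ for all these $Q$.

The even and odd requirements then involve disjoint sets of plaquettes. Indeed, if $3Q$ meets $3Q'$ and $Q$ is at least as large as $Q'$, then $Q'\subset7Q$. By (3.5), $Q$ and $Q'$ cannot carry requirements of opposite kinds. For the same reason, $3Q$ contains no plaquette fixed by a requirement of the opposite kind.

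The even requirements are increasing events for the even percolation, and the odd ones are decreasing. Each has probability at least $c$, and by (3.3) there are at most $CD(\pi)$ of them. By Harris' inequality within each family and independence between the two, they all hold with probability at least $e^{-CD(\pi)}$.

Suppose they hold. Consider a chosen diagonal on which $h$ is not constant, say an odd one. Its plaquette is even-forced but does not carry the even diagonal. So it falls under requirement 2 and is surrounded by an even circuit, and its cluster cannot reach the boundary. Thus $h$ is constant on every cluster meeting the boundary, and $\pi(\omega)=\pi$ by Lemma 2(ii). This proves Theorem 1. ∎

## 4. Surface tension and macroscopic limit

We begin with a way of assembling admissible maps.

**Lemma 4.** *Let $R$ be $\mathcal C$ or a lattice square. Let $T$ have unit edges, and let $G:R\to T$ be $(1-\eta)$-Lipschitz. Let $R_j\subset R$ be finitely many lattice squares. If $R=\mathcal C$, we assume their sides are at most $n$, and we also allow one $R_j$ to be the part of $\mathcal C$ above some height. Let $m_j\ge0$ satisfy*
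$$\operatorname{dist}(R_i,R_j)\ge(m_i+m_j+2)/\eta\qquad(i\ne j).$$
*Let $p_j$ be the probability that $R_j$ carries an admissible map within distance $m_j$ of $G$, and let $V$ be the number of plaquettes outside the $R_j$. Then, with probability at least $2^{-V}\prod_jp_j$, there is an admissible homomorphism $R\to T$ within distance $\max_jm_j+2$ of $G$.*

*Proof.* Condition on configurations in the $R_j$ which carry such maps $f_j$. The union of the $\hat f_j$ is 1-Lipschitz. Within one $R_j$ this is clear, and for $z\in R_i$, $z'\in R_j$,
$$d(\hat f_i(z),\hat f_j(z'))\le(1-\eta)|z-z'|+m_i+m_j+2\le|z-z'|.$$
By Lemma 1, it extends to a 1-Lipschitz map within distance $\max m_j+1$ of $G$. Round this extension, which does not change it on the $R_j$. Each remaining plaquette has a diagonal on which the result is constant. All these diagonals are chosen with probability $2^{-V}$. ∎

For $g\in[-1,1]^2$, let $p_\ell(g,\delta)$ be the probability that $[0,\ell]^2$ carries a real admissible function $f$ with $|f(z)-g\cdot z|\le\delta\ell$ at every vertex. Define
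$$\sigma(g)=\lim_{\delta\to0}\liminf_{\ell\to\infty}\big(-\ell^{-2}\log p_\ell(g,\delta)\big)=\lim_{\delta\to0}\limsup_{\ell\to\infty}\big(-\ell^{-2}\log p_\ell(g,\delta)\big).\tag{4.1}$$

To see that the two expressions agree, fill a square of side $L$ with squares of side $\ell$, separated by gaps $w=\lceil(2\delta\ell+2)/\eta\rceil$. Apply Lemma 4 with $G(z)=(1-\eta)g\cdot z$, multiplying the functions on the small squares by $1-\eta$. This gives
$$\limsup_{L\to\infty}\big(-L^{-2}\log p_L(g,3\eta)\big)\le-\ell^{-2}\log p_\ell(g,\delta)+\Big(1-\frac{\ell^2}{(\ell+w)^2}\Big)\log2.$$
Now let $\ell\to\infty$ along a sequence realizing the $\liminf$, then $\delta\to0$, then $\eta\to0$.

Clearly $\sigma$ is even and $\sigma(0)=0$. Rounding $g\cdot z$ shows that $\sigma\le\log2$. Since $p_\ell(g',\delta)\le p_\ell(g,2\delta)$ when $\|g-g'\|_\infty\le\delta/2$, the function $\sigma$ is lower semicontinuous.

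Let $F$ be a 1-Lipschitz map into a finite tree. At almost every point $z$ one of two things happens. Either $F(z)$ is interior to an edge and $F$ is differentiable at $z$ in the coordinate of that edge, or $F(z)$ is a vertex and $d(F(z'),F(z))=o(|z'-z|)$. This defines $\nabla F$ up to sign, with $\nabla F=0$ in the second case, and gives a meaning to (1.2).

We now rescale. Call *contour* any 1-Lipschitz map $\varphi$ from $\mathbb R/2\mathbb Z$ to a finite metric tree $T$. Define $\mathcal E(\varphi)$ as in (1.2), on the cylinder $(\mathbb R/2\mathbb Z)\times[0,\infty)$. By Lemma 1 there is a competitor which is constant for $y\ge1$, so $\mathcal E\le2\log2$. Write $d_\varphi(x,x')=d(\varphi(x),\varphi(x'))$ and $\|\varphi-\psi\|=\sup|d_\varphi-d_\psi|$.

A link pattern defines the contour $\bar\pi(x)=\varphi_\pi(nx)$ in the tree $T_\pi/n$, and $E(\pi)=n^2\mathcal E(\bar\pi)$.

**Proposition 1.** *For every contour $\varphi$ and every $\epsilon\in(0,1)$, there is an $n_0$ such that $n\ge n_0$ and $\|\bar\pi-\varphi\|\le\epsilon$ imply*
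$$\big|\,n^{-2}\log(A_n/A_\pi)-\mathcal E(\varphi)\big|\le C\epsilon.$$

*Proof.* Both bounds use the following covering. Let $F$ be a 1-Lipschitz map from $\{y\le H\}$ to $T$, with $H\ge1$. Put $\theta=\epsilon/H$, and let $\delta(z)>0$ be arbitrary. The Lebesgue differentiation and Vitali covering theorems provide finitely many disjoint closed squares $S_j$, of centers $z_j$ and sides $s_j\le1$, which cover all but an area $\theta$. Writing $g_j=\nabla F(z_j)$ and $\delta_j=\delta(z_j)$, they can be chosen so that:

- $\big|\int_{S_j}\sigma(\nabla F)-s_j^2\sigma(g_j)\big|\le\theta s_j^2$;
- if $g_j=0$, then $F$ is within $\delta_js_j$ of a constant on $S_j$;
- if $g_j\ne0$, then $F(S_j)$ lies in one edge, and there $F$ is within $\delta_js_j$ of an affine function of gradient $g_j$.

In particular,
$$\Big|\sum_js_j^2\sigma(g_j)-\int_{y\le H}\sigma(\nabla F)\Big|\le C\epsilon.\tag{4.2}$$

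*Lower bound on $A_\pi$.* Take a competitor $F$ of energy at most $\mathcal E(\varphi)+\epsilon$, constant for $y\ge H$. Use the covering with the constant $\delta=\theta\epsilon/10$.

Since $d_\varphi\le1$, we have $d_{\bar\pi}\le(1-\epsilon)d_\varphi+2\epsilon$. Lemma 1 therefore gives an $n(1-\epsilon)$-Lipschitz map $\Gamma:T\to T_\pi$ with $d(\Gamma\varphi(x),\varphi_\pi(nx))\le\epsilon n$. Put $G(z)=\Gamma(F(z/n))$.

Let $R_j$ be a lattice square of side $\ell_j=(1-\theta)s_jn+O(1)$ in the middle of $nS_j$, and let $m_j=2\delta s_jn$. Add the region $R_0=\{y\ge\lceil Hn\rceil\}$, with $m_0=0$. For large $n$ the hypotheses of Lemma 4 hold with $\eta=\epsilon$, and $V\le C\epsilon n^2$.

On $R_0$, and on $R_j$ when $g_j=0$, a constant map shows that $p_j=1$. If $g_j\ne0$, take a real admissible function on $R_j$ within $\delta\ell_j$ of the rescaled affine approximation of $F$. Divide it by $n$, project it onto the edge containing $F(S_j)$, and apply $\Gamma$. The result is admissible and within $m_j$ of $G$. So
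$$p_j\ge p_{\ell_j}(g_j,\delta)\ge e^{-(\sigma(g_j)+o(1))\ell_j^2}.$$
By Lemma 4 and (4.2), with probability at least $e^{-n^2(\mathcal E(\varphi)+C\epsilon)}$ there is an admissible homomorphism $f:\mathcal C\to T_\pi$ within $3\epsilon n$ of $\varphi_\pi$ on the boundary.

Translate this event upwards by an even height $w\in[3\epsilon n,3\epsilon n+2]$. The map equal to $\varphi_\pi$ at height $0$ and to the translate of $f$ at heights $y\ge w$ is 1-Lipschitz. Extend it, round it, and choose suitable diagonals in the $2nw$ plaquettes in between. This costs a factor $2^{-2nw}$, and Lemma 2(ii) then gives $\pi(\omega)=\pi$.

*Upper bound on $A_\pi$.* Lemma 1 gives a $(1/n)$-Lipschitz map $\Gamma':T_\pi\to T$ with $d(\Gamma'\varphi_\pi(nx),\varphi(x))\le\epsilon$. When $\pi(\omega)=\pi$, extend the map $f$ of Lemma 2(i) to a 1-Lipschitz map on $\mathcal C$, and put $F_\omega(z)=\Gamma'(f(nz))$.

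Cover each circle $y=2jn$, $j\ge1$, by $O(1)$ squares $Q$ of side $\lfloor n/3\rfloor$. By Lemma 3, the sum of their $N_Q$ exceeds $\epsilon n$ with probability at most $Ce^{-c\epsilon^2n^2}$. These events are independent for different $j$. Choose $H=H(\epsilon)$ so that, for large $n$, they occur for all $j\le H/2$ with probability at most $e^{-2n^2}$. This is negligible, since $\mathcal E\le2\log2<2$.

Outside this event, (2.1) shows that the restriction of $F_\omega$ to $\{y\le H\}$ belongs to the set $\mathcal K$ of 1-Lipschitz maps into $T$ such that:

- the boundary values are within $\epsilon$ of $\varphi$;
- some horizontal circle has an image of diameter at most $2\epsilon$.

The set $\mathcal K$ is compact in the uniform distance. Any $F\in\mathcal K$ can be turned into a competitor for $\mathcal E(\varphi)$. To do so, cut it at that circle and use Lemma 1 to add strips of height $\epsilon$ below and $2\epsilon$ above. Hence
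$$\int_{y\le H}\sigma(\nabla F)\ge\mathcal E(\varphi)-C\epsilon\qquad(F\in\mathcal K).\tag{4.3}$$

Fix $F\in\mathcal K$. By (4.1) we can choose $\delta(z)$ so that
$$\limsup_{\ell\to\infty}\ \ell^{-2}\log p_\ell(\nabla F(z),3\delta(z))\le-\sigma(\nabla F(z))+\theta.$$
Take the corresponding covering, and put $\rho=\min_j\delta_js_j$.

Suppose that $F_\omega$ is within $\rho$ of $F$. For each $j$ with $g_j\ne0$, project $F_\omega$ onto the edge containing $F(S_j)$ and rescale by $n$. On a lattice square of side $\ell_j=s_jn-O(1)$ inside $nS_j$, this gives a real admissible function within $3\delta_j\ell_j$ of an affine function of gradient $g_j$.

The existence of such a function depends only on the plaquettes of that square, so these events are independent. By (4.2) and (4.3), they hold together with probability at most $e^{-n^2(\mathcal E(\varphi)-C\epsilon)}$ for large $n$. Finally, $\mathcal K$ is covered by finitely many such balls of center $F$ and radius $\rho$, independently of $n$. ∎

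*Proof of Theorem 2.* The patterns $\pi$ and $N\pi$ have the same rescaled contour. Proposition 1 with $\varphi=\bar\pi$ and $\epsilon\to0$ thus gives the second statement. Applying the proposition to $N\pi$ with $\varphi=\bar\pi'$, and letting $N\to\infty$, gives
$$|\mathcal E(\bar\pi)-\mathcal E(\bar\pi')|\le C\|\bar\pi-\bar\pi'\|\tag{4.4}$$
for link patterns of any sizes.

The functions $d_{\bar\pi}$ are bounded and equicontinuous. So for each $\epsilon$, finitely many link patterns form an $\epsilon$-net among all of them. Proposition 1 for the members of this net, together with (4.4), gives
$$|n^{-2}\log(A_n/A_\pi)-\mathcal E(\bar\pi)|\le C\epsilon$$
for all $\pi$ once $n$ is large. ∎

Let $\mathcal X$ be the closure of the set of all $d_{\bar\pi}$ in the uniform norm. It is compact, and $\mathcal E$ extends to it by (4.4).

**Corollary.** *For a uniformly random FPL of size $n$, the function $d_{\bar\pi}$ satisfies a large deviation principle on $\mathcal X$ at speed $n^2$. The rate function is $\mathcal E$. It is Lipschitz, and*
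$$c\iint\frac{d(x,x')^2}{|x-x'|^2}\,dx\,dx'\le\mathcal E(d)\le C\iint\frac{d(x,x')^2}{|x-x'|^2}\,dx\,dx'.$$

*Proof.* There are at most $4^n$ link patterns. Every point of $\mathcal X$ is approached by patterns of all large sizes: take $N\pi$ and add a bounded number of little arches. The principle thus follows from Theorem 2 and (4.4). The bounds follow from Theorem 1 applied to $N\pi$, by dominated convergence, since the integrand is at most $1$. ∎

## 5. Relation to the six-vertex model and to plane partitions

Consider the six-vertex model with weights $(1,1,\sqrt3)$, so that $\Delta=-1/2$, on the torus of even side $L$. Let $Z_L(k)$ be the partition function restricted to configurations whose height function has periods $k=(k_1,k_2)$.

**Proposition 2.** *With either $\liminf$ or $\limsup$ in $L$,*
$$\sigma(g)=\log2-\lim_{\delta\to0}\lim_{L\to\infty}L^{-2}\log\sum_{|k/L-g|\le\delta}Z_L(k).$$

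*Proof.* Following Baxter, Kelland and Wu [17], orient the strands and give weight $e^{\pm i\pi/12}$ to each left or right quarter turn. Summing over diagonals gives the six-vertex weights. Summing instead over orientations gives $2\cos(\pi/3)=1$ for each contractible loop. Non-contractible loops have total turning zero, and there are at most $2L$ of them. Hence
$$Z_L(k)=2^{L^2}e^{O(L)}P_L(k),$$
where $P_L(k)$ is the probability of having an admissible homomorphism $\mathbb Z^2\to\mathbb Z$ with periods $k$.

Such a homomorphism has at most $2^{4L}$ possible restrictions to the boundary of $[0,L]^2$, up to a constant. One of them therefore occurs with probability at least $2^{-4L}P_L(k)$. Repeating it on a large array of independent squares gives
$$\sigma(k/L)\le-L^{-2}\log P_L(k)+O(1/L).$$
With lower semicontinuity, this proves one inequality.

For the other, take $k\in(2\mathbb Z)^2$ with $k/L=(1-\eta)g+O(1/L)$ and $|k_i|\le(1-\eta)L$. Repeat the proof of Lemma 4 with $G(z)=k\cdot z/L$, for the translates of one square of side $\ell=(1-O(\delta/\eta))L$. The periods are preserved if one extends by $z\mapsto\min_{z'}(\hat f(z')+|z-z'|)$ and takes $v+1$ as the parent of $v$. Thus $P_L(k)\ge2^{\ell^2-L^2}p_\ell(g,\delta)$. Now let $L\to\infty$, $\delta\to0$ and $\eta\to0$. ∎

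The problem (1.2) is convex. First, $\sigma$ is convex. To see this, apply Lemma 4 to $1-\eta$ times a function whose gradient alternates between $g$ and $g'$ in thin stripes of equal width, filled with small squares. This gives $\sigma(\frac{g+g'}2)\le\frac12(\sigma(g)+\sigma(g'))$.

Next, let $F$ be the pointwise midpoint of two competitors $F_0,F_1$. The distance in a tree is convex, so $F$ is a competitor and
$$|\nabla F\cdot v|\le\tfrac12\big(|\nabla F_0\cdot v|+|\nabla F_1\cdot v|\big)\quad\text{for all }v.$$
Thus $\nabla F=\frac12(t_0\nabla F_0+t_1\nabla F_1)$ with $|t_i|\le1$. As $\sigma$ is even and convex, the energy of $F$ is at most the average of the two energies.

When $\pi$ consists of three sets of $a,b,c$ nested arches, $T_\pi$ is a tripod, and $A_\pi$ counts plane partitions in an $a\times b\times c$ box [3,5]. Theorem 2 and MacMahon's formula then evaluate the variational problem. With $m(x)=\frac12x^2\log x$ and $n=a+b+c$,
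$$E(\pi)=n^2\log\tfrac{3\sqrt3}4-m(n)-m(a)-m(b)-m(c)+m(a+b)+m(b+c)+m(c+a).$$
So a free-fermionic formula gives the exact minimum of an interacting six-vertex functional.

## 6. Conclusion

The number of FPL with a given link pattern is governed by the metric of the dual tree. The sum (1.1) determines $\log(A_n/A_\pi)$ up to a constant factor for every pattern. The minimum (1.2) determines it to leading order whenever it is of order $n^2$.

Several questions remain open. We do not evaluate (1.2) in closed form for a general tree. Between the orders $n$ and $n^2$ we do not obtain the sharp constant. The free energy is quadratic at small slopes along a lattice axis [18], which suggests that the answer there is a Dirichlet energy, but this is not proved here. Finally, our arguments take place on the percolation side of the correspondence. They count the FPL with link pattern $\pi$, but do not describe their typical shape or the dependence on spectral parameters asked about in [3].

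## Appendix A. Proof of the bound on crossing strands

We prove Lemma 3 by the coarse-graining argument of [11]. We may work in the plane. Let $s$ be the side of $Q$, and note that $N_Q\le4s$.

The crossing pieces cut the annulus into sectors. Each piece is bordered by an even path which crosses the annulus inside one of the two adjacent sectors. So there are at least $N_Q/2$ edge-disjoint even crossings. For $s\ge s_0$, an odd circuit prevents any such crossing with probability at least $c$. By the BK inequality, $\mathbb E\,e^{aN_Q}\le C$ for some absolute $a>0$. For $s<s_0$ this bound is trivial.

Now let $7\le m\le s$. Cover the annulus by $O(m^2)$ squares $q$ from a grid of mesh $\lceil s/m\rceil\le2s/m$. Each crossing piece meets at least $m/2$ of them, and for each of these it crosses $3q\setminus q$. Hence
$$\sum_qN_q\ge mN_Q/2.$$
The squares $q$ fall into nine classes, within each of which the $N_q$ are independent. Hölder's inequality gives $\mathbb E\exp(\frac a9\sum_qN_q)\le C^{m^2}$, and so
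$$\mathbb P(N_Q\ge k)\le C^{m^2}e^{-amk/18}.$$
Take $m=\lfloor\epsilon k\rfloor$ for a small constant $\epsilon\le1/4$. Then $\mathbb P(N_Q\ge k)\le e^{-ck^2}$ for $C\le k\le4s$, which proves the lemma. ∎
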